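# Gonality and irrationality in towers of étale covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the covering gonality tends to infinity in every tower of finite étale covers with big monodromy, unless the tower is commensurable with one whose base is not of log general type. This applies to all big local systems with semisimple monodromy; such growth was previously known for curves and for variations of Hodge structure. Granting the existence of good minimal models, hence unconditionally up to dimension three, we also determine the projective varieties whose étale covers have bounded degree of irrationality along a cofinal family. Their étale fundamental groups are virtually abelian.

## 1. Introduction

The main theorem involves two notions, measures of irrationality and towers of covers, which we describe first.

### 1.1. Measures of irrationality

**1.1.1. Notation.** Let $V$ be a complex variety of positive dimension. We use three birational invariants (see [BDELU], [CM]):

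- the *covering gonality* $\operatorname{cg}(V)$, the least gonality of the general member of a family of curves dominating $V$;
- the *degree of irrationality* $\operatorname{irr}(V)$, the least degree of a dominant rational map $V\dashrightarrow \mathbb P^{\dim V}$;
- the least degree of irrationality $\operatorname{uirr}(V)$ of a variety dominating $V$.

Pulling back lines gives $\operatorname{cg}\le\operatorname{uirr}\le\operatorname{irr}$. If $V'\dashrightarrow V$ is dominant and generically finite of degree $e$, then
$$\operatorname{cg}(V)\le \operatorname{cg}(V')\le e\operatorname{cg}(V),\qquad \operatorname{uirr}(V)\le \operatorname{uirr}(V')\le e\operatorname{uirr}(V).\tag{1.1}$$

**1.1.2. Behaviour under covers.** When do these invariants tend to infinity along a tower of finite étale covers?

- For curves the question is well understood. See Abramovich [Abr] and Poonen [Poo] for modular curves, Cadoret and Tamagawa [CT] for $\ell$-adic towers, and Ellenberg, Hall and Kowalski [EHK] for expanders.
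- In higher dimension, Brunebarbe [Bru] treated the congruence covers of an integral variation of Hodge structure with quasi-finite period map. Using Arakelov inequalities, he proved that the minimal gonality of all curves in these covers tends to infinity.

To our knowledge the question has remained open outside Hodge theory, even for surfaces of general type with large fundamental group. One difficulty is that the usual lower bounds require sections of the canonical bundle itself, whereas a large fundamental group directly provides only pluricanonical sections.

### 1.2. Towers

**1.2.1. Definition.** A *tower* $(X,\rho)$ is a smooth variety $X$ of positive dimension together with a continuous homomorphism $\rho\colon\pi_1(X)\to\Gamma$ to a profinite group. Equivalently, it is a $\Gamma$-torsor on $X$.

Its *levels* are the connected covers defined by the subgroups $\rho^{-1}(N)$, for $N$ open and normal in $\Gamma$. Since $\pi_1(X)$ is topologically finitely generated, we may fix a cofinal chain of levels
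$$\cdots\to X_2\to X_1\to X_0=X .$$
We write $\Gamma_m$ for the Galois group of $X_m\to X$. By (1.1) the sequence $\operatorname{cg}(X_m)$ is non-decreasing, and we call its limit the *gonality* of the tower.

The tower is *big*, or generically large in the language of [Kol], if $\rho$ has infinite image on the normalization of every positive-dimensional subvariety through a very general point of $X$.

**1.2.2. Commensurability.** Two towers $(X,\rho)$ and $(X',\rho')$ with the same group $\Gamma$ are *commensurable* if there is a smooth variety $Z$, with dominant generically finite morphisms to $X$ and $X'$, on which the two torsors become isomorphic. This is an equivalence relation. It preserves bigness and, by (1.1), the boundedness of $\operatorname{cg}$ and of $\operatorname{uirr}$ on the levels.

**Example 1.1.** A tower on an abelian scheme of positive relative dimension has finite gonality. Indeed, every connected finite étale cover of an abelian variety $A$ is dominated by $A$ itself. Apply this to the geometric generic fibre.

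**Example 1.2.** Let $X$ be a double cover of an abelian surface $A$, branched along a smooth ample curve. Then $K_X$ is ample and $\pi_1(X)=\pi_1(A)$ (see [Nor]). Yet all finite étale covers of $X$ have covering gonality at most $2\operatorname{cg}(A)$. So it is not enough to assume that the base is of general type: the whole commensurability class matters.

### 1.3. Main result

**Main theorem.** *Let $(X,\rho)$ be a big tower whose levels have bounded covering gonality. Then it is commensurable with a tower $(X',\rho')$ such that $X'$ is not of log general type. If $X$ is projective, then $X'$ can be taken projective.*

No assumption is made on the group. For linear groups we obtain the following.

**Corollary A.** *Let $X$ be a smooth variety and $\varrho\colon\pi_1^{\rm top}(X)\to \operatorname{GL}_r(\mathbb C)$ a representation with image $\Lambda$.*

1. *Suppose that $\varrho$ is big and that the Zariski closure of $\Lambda$ is semisimple. Let $\Lambda_1\supset\Lambda_2\supset\cdots$ be normal subgroups of finite index with trivial intersection. Then the covering gonality of the corresponding covers of $X$ tends to infinity.*
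2. *Suppose only that $\Lambda$ is not virtually solvable. Then for every $k$ there is a finite étale cover of $X$ such that every variety dominating it has degree of irrationality greater than $k$.*

For arbitrary groups we use the following statement.

> $(\mathrm{GM}_d)$ Every smooth projective variety of dimension at most $d$ with pseudoeffective canonical class has a good minimal model.

It is a classical theorem for $d\le3$. Proofs in all dimensions have recently been announced ([OAI], [HJL]), but we keep it as an explicit hypothesis.

**Corollary B.** *Let $X$ be a smooth projective variety of dimension $d\geq 1$, and assume $(\mathrm{GM}_d)$.*

1. *Suppose that the tower of all finite étale covers of $X$ is big. Then their covering gonality is bounded if and only if this tower is commensurable with a tower on an abelian scheme of positive relative dimension. In that case an open subgroup of $\pi_1(X)$ has an infinite abelian normal subgroup.*
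2. *The degree of irrationality is bounded on a cofinal family of finite étale covers of $X$ if and only if, for some finite étale cover $X'$, the Albanese map is surjective and induces an isomorphism $\pi_1(X')\cong\pi_1(\operatorname{Alb}X')$.*

These results give no rate of growth. Unlike those of [Bru], they concern nested covers and curves that move in covering families.

The proof of the main theorem has two ingredients. The first says that, on a cover, a small proportion of the components of a divisor imposes few conditions on sections.

**Theorem 1.** *Let $Y$ be a smooth projective variety, $L$ an ample divisor, $F$ a component of a simple normal crossing divisor $E$, and $M\ge1$ an integer. There is $\eta>0$ with the following property.*

*Let $\pi\colon Y'\to Y$ be a finite Galois cover, with $Y'$ normal, which is étale over $Y\smallsetminus E$. Then $\pi^*F$ is a sum of pairwise disjoint effective Cartier divisors with irreducible supports. If $\Sigma$ is the sum of a proportion at most $\eta$ of them, then a positive multiple of $\pi^*L-M\Sigma$ has a non-zero section.*

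The dimension count behind it is the one used for weak Lefschetz theorems ([Nor], [NR]). Comparing degrees on a cover through images of fundamental groups, in order to gain positivity, is also the technique of [Bru] and [BM].

The second ingredient describes the fibres of the gonal maps. Let $G\subset\mathfrak S_k$ be a transitive subgroup. A *$G$-family* on a variety $V$ consists of:

- a smooth projective family of connected curves $\mathcal C\to T$, with a faithful action of $G$ on the fibres whose quotient is $\mathbb P^1$;
- a $G$-equivariant rational map $\varphi=(\varphi_1,\dots,\varphi_k)\colon\mathcal C\dashrightarrow V^k$ whose components are dominant and non-constant on the general fibre.

**Theorem 2.** *Let $(X,\rho)$ be a big tower whose gonality $k$ is finite and is the least in its commensurability class. There are a transitive subgroup $G\subset \mathfrak S_k$ and closed subvarieties $Z_m\subset X_m^k$, with $Z_{m+1}$ mapping onto $Z_m$, such that:*

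1. *for every $m$ and every proper closed subset $B\subset Z_m$, there are arbitrarily large $n$ and $G$-families on $X_n$ whose image in $X_m^k$ lies in $Z_m$ but not in $B$;*
2. *if $H_m\subset\Gamma_m^k$ is the stabilizer of $Z_m$ and $i\ne j$, then the proportion of elements $h\in H_m$ with $h_i=h_j$ tends to $0$ as $m\to\infty$.*

For curves, descending a gonal map through a tower is a familiar step ([Poo], [CT]). Here the descent may lead to a different variety, as in Example 1.2.

The two theorems combine as follows. On a variety of log general type, the genus of a moving curve, corrected by its number of punctures, is at least proportional to its degree. High in the tower the punctures are negligible, so a map of bounded degree to $\mathbb P^1$ must have many ramification points. At such a point two of the maps $\varphi_i$ agree. By Theorem 2 this happens along a small proportion of the components of a divisor, and by Theorem 1 the curve meets those components too rarely.

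*Organization of the paper.* Sections 2 and 3 prove Theorems 1 and 2. Section 4 proves the main theorem, and Section 5 its corollaries.

*Conventions.* Varieties are irreducible and quasi-projective over $\mathbb C$, and covers are connected. The symbol $\pi_1$ denotes the étale fundamental group, with base points omitted. We often use that a dominant morphism of normal varieties induces a map of fundamental groups, étale or topological, whose image has finite index.

## 2. Positivity

### 2.1. Proof of Theorem 1

By Abhyankar's lemma, $Y'$ is locally the quotient, by a finite group, of a polydisc whose coordinates are roots of local coordinates adapted to $E$. Hence $\pi^{-1}(F)$ is locally irreducible, and its irreducible components are disjoint. This gives the stated decomposition of $\pi^*F$. The Galois group permutes the summands transitively.

Let $d=\dim Y$. Choose $A$ such that $A$ and $A+F$ are very ample, and put $L'=L+MA$. We show that any positive
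$$\eta<\frac{L^d}{d\,M\,(L'^{\,d-1}\cdot F)}$$
works.

Let $r\ge1$ and $0\le j<Mr$. The divisor
$$rL'-(rL-jF)=(Mr-j)A+j(A+F)$$
is base point free. Multiplying by a general section of it gives
$$h^0\big(\pi^*F,\ \pi^*(rL-jF)\big)\le h^0\big(\pi^*F,\ r\pi^*L'\big).$$
Filter the structure sheaf of $Mr\,\pi^*F$ by the powers of the ideal of $\pi^*F$. Since $\pi^*L$ is Galois invariant, we get
$$\begin{aligned}
h^0(Mr\Sigma,\ r\pi^*L)&\le\eta\, h^0(Mr\,\pi^*F,\ r\pi^*L)\\
&\le \eta Mr\,h^0(\pi^*F,\ r\pi^*L')\\
&=\eta M\deg(\pi)\frac{L'^{\,d-1}\cdot F}{(d-1)!}\,r^d+O(r^{d-1}).
\end{aligned}$$
On the other hand,
$$h^0(Y',r\pi^*L)=\deg(\pi)\frac{L^d}{d!}\,r^d+O(r^{d-1}).$$
For large $r$, restriction to $Mr\Sigma$ therefore has a non-zero kernel. ∎

### 2.2. Moving curves

We recall the standard lower bound for the genus.

**Lemma 2.1.** *Let $\bar X$ be a smooth projective variety and $D$ a simple normal crossing divisor. Let $u\colon C\to\bar X$ be the general member of a dominant family of non-constant maps from smooth projective curves. Then*
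$$\deg u^*(K_{\bar X}+D)\le 2g(C)-2+\#u^{-1}(D).$$

*Proof.* Cut down and shrink the base $T$ of the family $\mathcal C\to T$. We may then assume that $T$ is smooth, that $u\colon \mathcal C\to\bar X$ is a dominant generically finite morphism, and that $S=u^{-1}(D)_{\rm red}$ is étale over $T$. By the logarithmic ramification formula, $K_{\mathcal C}+S-u^*(K_{\bar X}+D)$ is effective. Restrict it to a general fibre. ∎

## 3. Monodromy

### 3.1. Saturated towers

A tower $(X,\rho)$ is *saturated* if $X=\bar X\smallsetminus D$, with $\bar X$ smooth projective and $D$ a simple normal crossing divisor, and the following holds. For every holomorphic map $u$ from a disc to $\bar X$ with $u^{-1}(D)=\{0\}$, the monodromy of $\rho$ along a small loop around $0$ is non-trivial.

The levels of a saturated tower are again saturated. The next lemma adapts the usual extension of a local system across the part of the boundary where its monodromy is finite.

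**Lemma 3.1.** *Some level of any tower is birational, compatibly with the torsors, to a saturated tower.*

*Proof.* Choose a simple normal crossing compactification $(\bar X,D)$. For each stratum of $D$ of codimension $r$, the loops around its branches define a homomorphism $\mathbb Z^r\to\Gamma$, up to conjugation. The images have finite torsion subgroups, so some open normal subgroup of $\Gamma$ meets all these torsion subgroups trivially.

Pass to the corresponding level, with a compactification lying over $\bar X$. All the local images are now torsion-free. Thus the kernel of each map $\mathbb Z^r\to\Gamma$ is the set of integral points of a rational subspace $R\subset\mathbb R^r$.

After a toroidal modification, with $\bar X$ still smooth and projective [KKMS, Chapter II], each $R\cap\mathbb R_{\ge0}^r$ is a union of cones of the subdivided cone complex. Let $D^\sharp$ be the union of the new boundary components with non-trivial monodromy. The torsor extends to $\bar X\smallsetminus D^\sharp$.

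Let $u$ be a disc with $u^{-1}(D^\sharp)=\{0\}$. Its loop is a combination, with positive coefficients, of the loops around the branches of $D^\sharp$ through $u(0)$. So it lies in the relative interior of the cone spanned by these branches. If its monodromy were trivial, this whole cone would lie in the kernel, contrary to the definition of $D^\sharp$. ∎

Say that a tower is *finitely ramified* if the monodromy around every prime divisor, on every smooth birational model, has finite order. This holds when $X$ is projective. It is preserved by commensurability and by passing to a quotient of $\Gamma$. It also descends along a dominant morphism $X\to Y$ from which the torsor is pulled back, because every prime divisor over $Y$ is dominated by one over $X$.

In a saturated tower, the loops around the components of $D$ have infinite order. Hence:

$$\text{a saturated, finitely ramified tower has projective base.}\tag{3.1}$$

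### 3.2. Proof of Theorem 2

We may replace $\Gamma$ by the image of $\rho$, so that $\Gamma=\varprojlim\Gamma_m$.

**3.2.1. The varieties $Z_m$.** For large $n$, the level $X_n$ has a covering family of curves with maps of degree $k$ to $\mathbb P^1$. Take the Galois closure of this map on the geometric generic fibre and spread it out. The $k$ conjugates of the map to $X_n$ define a $G$-family on $X_n$, for some transitive $G\subset\mathfrak S_k$. After passing to a subsequence of indices $n$, the group $G$ is fixed.

For $m\le n$, let $W_{n,m}\subset X_m^k$ be the closure of the image of this family. By Noetherianity, there is a minimal closed subset $Z_0\subset X^k$ containing infinitely many $W_{n,0}$, and it is irreducible. Keep only these $n$, repeat the argument for $m=1,2,\dots$, and take a diagonal subsequence. We obtain subvarieties $Z_m\subset X_m^k$ such that:

- $Z_m$ contains $W_{n,m}$ for all but finitely many $n$;
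- a proper closed subset of $Z_m$ contains $W_{n,m}$ for only finitely many $n$.

These properties give (1). They also show that $Z_m$ is stable under $G$ and that $Z_{m+1}$ maps onto $Z_m$.

In particular $Z_m$ is an irreducible component of the preimage of $Z_0$. Over the smooth locus of $Z_0$ it is a Galois étale cover with group $H_m$. The group $H=\varprojlim H_m\subset\Gamma^k$ is the image of the fundamental group of that smooth locus, and $G$ normalizes it.

Write $i\sim j$ if the closed subgroup $\{h\in H: h_i=h_j\}$ is open in $H$. This is a $G$-invariant equivalence relation. The proportion in (2) tends to the Haar measure of that subgroup, which is zero unless $i\sim j$. It remains to prove that the equivalence classes are singletons.

**3.2.2. A commensurable tower.** Let $I$ be the class of $1$, and $G_I\subset G$ its stabilizer. By transitivity, $[G:G_I]=k/\#I$.

Let $V_m\subset X_m^I$ be the closure of the projection of $Z_m$. It is an irreducible component of the preimage of $V_0$. Let $H'_m\subset \Gamma_m^I$ be its stabilizer, and put $H'=\varprojlim H'_m$.

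Since $Z_0\to V_0$ is dominant, the projection of $H$ is open in $H'$. By the definition of $I$, the diagonal elements therefore form an open subgroup of $H'$. Choose $l$ so large that:

- the kernel of $H'\to H'_l$ is a closed subgroup $\Delta\subset\Gamma$ embedded diagonally;
- the kernel of the action of $G_I$ on $V_m$ is the same for all $m\ge l$.

Let $\bar G$ be the quotient of $G_I$ by this common kernel. Let $U\subset V_l$ be a smooth, dense, $\bar G$-stable open subset on which $\bar G$ acts freely, and let $U_m\subset V_m$ be its preimage.

The $U_m$ form a $\Delta$-torsor over $U$. Each projection $p_i\colon U_m\to X_m$, for $i\in I$, is $\Delta$-equivariant. Consequently all the maps $p_i\colon U\to X$ pull the given $\Gamma$-torsor back to the same torsor, namely the one induced from $(U_m)$.

**Claim.** *The dominant morphism $p_1\colon U\to X$ is generically finite.*

*Proof of the Claim.* Otherwise there is a curve $R$ in a fibre of $p_1$ through a very general point of $U$. The torsor is trivial on $R$. Since $U\to X^I$ is quasi-finite, some $p_i$ is non-constant on $R$. Then $p_i(R)$ is a curve through a very general point of $X$, and $\rho$ has finite image on its normalization. This contradicts bigness. ∎

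Permutations of the factors commute with the diagonal action of $\Delta$. So the $\Delta$-torsor $(U_m)$ is $\bar G$-equivariant and descends to $X'=U/\bar G$. This gives a tower $(X',\rho')$ with levels $U_m/\bar G$. By the Claim, it is commensurable with $(X,\rho)$ through $U$.

**3.2.3. Its gonality.** Fix $m\ge l$. For large $n$, the $n$-th family $\mathcal C$ maps $G_I$-equivariantly to $V_m$. This map is dominant, because its composite with $p_1$ is dominant and $\dim V_m=\dim X$. It is non-constant on the general fibre.

Thus $\mathcal C/G_I\dashrightarrow V_m/\bar G$ is a covering family of curves, and these curves map to $\mathbb P^1$ with degree $[G:G_I]$. The gonality of $(X',\rho')$ is therefore at most $k/\#I$. By the minimality of $k$, we get $\#I=1$. ∎

## 4. Proof of the main theorem

### 4.1. Setup

Replace $(X,\rho)$ by a commensurable tower of least gonality $k$. Passing to a birational model of a level does not change the gonality. So by Lemma 3.1 we may assume that the tower is saturated, with compactification $(\bar X,D)$. If the original base was projective, then so is the new one, by (3.1).

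We assume that $K_{\bar X}+D$ is big and derive a contradiction.

Take $G$ and $Z_m$ from Theorem 2. If $Z_m$ lies in the diagonal $\{x_i=x_j\}$, then $h_i=h_j$ for all $h\in H_m$, since $\Gamma_m$ acts freely on $X_m$. Hence some $Z_l$ lies in no diagonal. Replace $X$ by $X_l$ and renumber the levels. The tower remains saturated and its base remains of log general type. Property (2) persists, because each $H_m$ is replaced by a subgroup of index $\#H_l$. So we may assume that $Z_0$ lies in no diagonal.

Choose a resolution $Y$ of the closure of $Z_0$ in $\bar X^k$, with projections $p_i\colon Y\to\bar X$. Choose it so that there is a simple normal crossing divisor $E$ for which each $p_i^{-1}(D)$, and each locus $\{p_i=p_j\}$ with $i\neq j$, is a union of components of $E$. Put $Y^\circ=\bigcap_i p_i^{-1}(X)$.

Let $\pi_m\colon Y_m\to Y$ be the normalization of $Y$ in the function field of $Z_m$. It is Galois with group $H_m$. The open subset $Y_m^\circ=\pi_m^{-1}(Y^\circ)$ is a connected component of $Y^\circ\times_{X^k}X_m^k$. It is therefore étale over $Y^\circ$ and has projections $p_{m,i}\colon Y^\circ_m\to X_m$.

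Fix an ample divisor $L$ on $Y$. Each $p_i$ is dominant and $Y\to\bar X^k$ is generically finite onto its image, so $\sum_i p_i^*(K_{\bar X}+D)$ is big. Choose an integer $c\geq 1$ and an effective divisor $B_0$ such that
$$c\sum_i p_i^*(K_{\bar X}+D)\sim L+B_0,\qquad cL-\sum_i p_i^*D\ \text{ is ample}.\tag{4.1}$$

Call $(F,i,j)$ a *triple* if $i\ne j$ and $F$ is a component of $\{p_i=p_j\}$ meeting $Y^\circ$. Let $t$ be the number of triples, and fix an integer
$$M>ck\,(k!+1)(c+t).\tag{4.2}$$

### 4.2. Choice of the level and of the curve

Given a triple $(F,i,j)$, call a component $F'$ of $\pi_m^{-1}(F)$ *special* if $p_{m,i}=p_{m,j}$ on $F'\cap Y_m^\circ$.

The group $H_m$ permutes the components transitively. If $F'$ is special, then $hF'$ is special exactly when $h_i=h_j$. By Theorem 2(2), the proportion of special components therefore tends to $0$.

Fix $m$ so large that Theorem 1 applies, with our $M$, to every triple. Let $\Sigma_{F,i,j}$ be the part of $\pi_m^*F$ supported on the special components. A positive multiple of $\pi_m^*L-M\Sigma_{F,i,j}$ is then linearly equivalent to an effective divisor. Let $B\subset Y_m$ be the union of these effective divisors and of $\pi_m^{-1}(E\cup B_0)$.

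Next consider discs meeting $D$ only at the origin, with total multiplicity at most $M$. Their monodromies fall into finitely many conjugacy classes of $\Gamma$, and these are non-trivial by saturation. Choose $n_0\ge m$ such that they remain non-trivial in $\Gamma_{n_0}$.

Since $Y_m$ is birational to $Z_m$, Theorem 2(1) gives a $G$-family on some $X_n$, with $n\ge n_0$, whose general member lifts to a morphism $\varphi\colon C\to Y_m$ with image not contained in $B$. Put
$$\delta=\deg\varphi^*\pi_m^*L>0,\qquad \varphi_i=p_i\circ\pi_m\circ\varphi\colon C\to\bar X.$$

### 4.3. Counting ramification points

Let $s$ be the number of points of $C$ that are not mapped to $Y_m^\circ$. Each $\varphi_i$ lifts to $X_n$ away from $\varphi_i^{-1}(D)$. By the choice of $n_0$, every point of $\varphi_i^*D$ has multiplicity greater than $M$. Hence (4.1) gives
$$s\le \frac1M\sum_i\deg\varphi_i^*D\le\frac{c\,\delta}{M}.\tag{4.3}$$

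Let $f$ be the number of points of $\varphi^{-1}(Y_m^\circ)$ with non-trivial stabilizer in $G$. Let $P$ be such a point. Some element fixing $P$ sends an index $i$ to an index $j\ne i$, so by equivariance
$$p_{m,i}(\varphi(P))=p_{m,j}(\varphi(P)).$$
Thus $\varphi(P)$ lies on a component $F'$ of $\pi_m^{-1}(F)$, for some triple $(F,i,j)$.

On the connected set $F'\cap Y_m^\circ$, the maps $p_{m,i}$ and $p_{m,j}$ lift the same map to $X$ and agree at one point. They are therefore equal, and $F'$ is special. Since $\varphi(C)\not\subset B$, it follows that
$$f\le\sum_{(F,i,j)}\deg\varphi^*\Sigma_{F,i,j}\le\frac{t\,\delta}{M}.\tag{4.4}$$

As $C/G\cong\mathbb P^1$, the Riemann–Hurwitz formula gives $2g(C)-2\le k!\,(s+f)$. Now apply (4.1), Lemma 2.1 for each $\varphi_i$, and the bounds (4.3) and (4.4):
$$\delta\le c\sum_i\deg\varphi_i^*(K_{\bar X}+D)\le ck\,\big(2g(C)-2+s\big)\le \frac{ck\,(k!+1)(c+t)}{M}\,\delta .$$
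This contradicts (4.2). ∎

## 5. Applications

### 5.1. Proof of Corollary A

We use two results of Cadorel, Deng and Yamanoi [CDY, Theorem A and Corollary B], which extend work of Zuo and of Campana, Claudon and Eyssidieux in the projective case.

- A smooth variety with a big, Zariski-dense representation into a semisimple complex group is of log general type.
- After a finite étale cover and a birational modification, any Zariski-dense representation into such a group is pulled back from a big Zariski-dense one along a dominant morphism.

(1) The group $\Lambda$ embeds in $\Gamma=\varprojlim\Lambda/\Lambda_n$, so $\varrho$ defines a big tower. Suppose that its gonality is finite. The main theorem gives a tower $(X',\rho')$, commensurable with it through some $Z$, such that $X'$ is not of log general type.

Let $X''\to X'$ be the finite étale cover defined by the image of $\pi_1^{\rm top}(Z)$. After conjugation, $\rho'$ maps $\pi_1^{\rm top}(X'')$ onto a finite-index subgroup of $\Lambda$. This is a big representation with semisimple Zariski closure. Hence $X''$ is of log general type, and so is $X'$, a contradiction.

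(2) Pass to a finite étale cover on which the Zariski closure of the monodromy is connected, and divide this group by its radical. The quotient is semisimple and non-trivial. By the second result above, a further finite étale cover of $X$ dominates a variety $Y$ carrying a representation as in (1), compatibly with the representations.

Finitely generated linear groups are residually finite, so (1) gives covers $Y_n$ with $\operatorname{cg}(Y_n)\to\infty$. Each $Y_n$ is dominated by a finite étale cover of $X$, and that cover has $\operatorname{uirr}\ge\operatorname{cg}(Y_n)$. ∎

### 5.2. Abelian fibrations

The next lemma is a weak form of the structure predicted by Kollár [Kol] for varieties with generically large fundamental group.

**Lemma 5.1.** *Assume $(\mathrm{GM}_d)$. Let $(V,\rho)$ be a big tower, with $V$ projective of dimension at most $d$ and not of general type. Then it is commensurable with a tower on an abelian scheme of positive relative dimension.*

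*Proof.* By bigness $V$ is not uniruled. So $K_V$ is pseudoeffective [BDPP], and $\kappa(V)\ge0$ by $(\mathrm{GM}_d)$. A very general fibre of the Iitaka fibration has positive dimension, and it has a terminal model with numerically trivial canonical class.

By [GKP, Corollary 3.6], this model has a quasi-étale cover $A\times W$, where $A$ is an abelian variety and every quasi-étale cover of $W$ has irregularity zero. The variety $W$ is terminal, hence smooth in codimension two.

Suppose that $\dim W>0$. By bigness, a resolution $\tilde W$ has Galois étale covers $W'$ of arbitrarily large degree $e$. The diagonal of $W'\times W'$ is one of the $e$ components lying over the diagonal of $\tilde W\times\tilde W$. Apply Theorem 1 to the blow-up of the latter diagonal, and fix a sufficiently ample line bundle $N$ on $\tilde W$.

For every $M$ we obtain, for some $W'$ and some $r$, a non-zero section of the pull-back of $(N\boxtimes N)^{r}$ that vanishes along the diagonal to an order $j\ge Mr$. Its leading term is a non-zero section of $\operatorname{Sym}^j\Omega\otimes N^{2r}$ on $W'$. The product of its Galois conjugates is a non-zero section of $\operatorname{Sym}^{je}\Omega\otimes N^{2re}$ on $\tilde W$.

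Since $M$ is arbitrary, the reflexive cotangent sheaf of $W$ is pseudoeffective. Höring and Peternell [HP, Theorem 1.6] prove that a canonical variety with this property, smooth in codimension two and with $K\equiv0$, has a quasi-étale cover of positive irregularity. This is a contradiction, so $W$ is a point.

The very general fibre of the Iitaka fibration, and hence its geometric generic fibre, is thus the image of an abelian variety under a dominant generically finite rational map. Spreading out gives an abelian scheme $\mathcal A\to S$ over a smooth base, with a dominant generically finite rational map to $V$. This map is defined outside codimension two, so the pulled-back torsor extends to $\mathcal A$. ∎

### 5.3. Proof of Corollary B

**5.3.1. Covering gonality.** Assertion (1) follows from the main theorem, Lemma 5.1 and Example 1.1. The abelian normal subgroup is the image of the fundamental group of a fibre of the abelian scheme. It is infinite by bigness.

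**5.3.2. Degree of irrationality.** Suppose first that $X'\to A=\operatorname{Alb}X'$ is surjective and induces an isomorphism on $\pi_1$. Lift it to a dominant generically finite map $X'\dashrightarrow A\times\mathbb P^r$, of degree $e$ say. The pull-backs of $X'$ by the multiplication maps of $A$ are cofinal among the covers of $X$. Each has degree of irrationality at most $e\operatorname{irr}(A\times\mathbb P^r)$.

Conversely, suppose that $\operatorname{irr}$ is bounded on a cofinal family. Then $\operatorname{uirr}$ is bounded on all finite étale covers of $X$.

**Claim.** *Consider a finitely ramified tower of dimension at most $d$, with $\operatorname{uirr}$ bounded on its levels. Then its monodromy group is virtually solvable.*

*Proof of the Claim.* We argue by induction on the dimension. By Lemma 3.1 and (3.1), we may assume that the base is projective.

Consider the Shafarevich map of the tower [Kol, Theorem 4.1]. It is a rational fibration which contracts a subvariety through a very general point exactly when the monodromy on its normalization is finite. If its target is a point, the monodromy group is finite and we are done.

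Otherwise, pass to a level that kills the finite monodromy of the general fibre, and take the Stein factorization. The torsor then descends to a big tower on an open subset of the target. This tower is finitely ramified, and $\operatorname{uirr}$ is bounded on its levels.

By Lemma 3.1, (3.1), the main theorem and Lemma 5.1, it is commensurable with a tower on an abelian scheme $\mathcal A\to S$ of positive relative dimension. The monodromy of a fibre is an abelian normal subgroup. If $S$ is a point, we are done. If not, dividing by this subgroup gives a finitely ramified tower on $S$ whose levels are dominated by those on $\mathcal A$. The induction hypothesis applies to it. ∎

In particular $\pi_1(X)$ is virtually solvable.

**Claim.** *The Albanese map of every finite étale cover $X'$ of $X$ is surjective.*

*Proof of the Claim.* If not, then by Ueno's theorem [Uen, Theorem 10.9] $X'$ maps onto a positive-dimensional subvariety $V$ of general type of an abelian variety $A$. On a resolution of $V$, the homomorphism to $\pi_1(A)$ defines a big tower. Its levels are dominated by finite étale covers of $X'$, so its gonality is finite.

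By the main theorem, this tower is commensurable with one on a projective variety $V'$ that is not of general type. We may take the variety $Z$ that relates them to be projective.

The kernel of $H_1(Z,\mathbb Q)\to H_1(V',\mathbb Q)$ maps to zero in $H_1(A,\mathbb Q)$. Passing to Albanese varieties, we find an integer $e\ge1$ such that the composite of $Z\to A$ with multiplication by $e$ factors through $V'$. So $V'$ maps generically finitely onto $[e](V)$. The latter has finite stabilizer in $A$, as $V$ does, and is therefore of general type. Then $V'$ is of general type, a contradiction. ∎

Let $\Lambda$ be the image of $\pi_1^{\rm top}(X)$ in $\pi_1(X)$. It is virtually solvable. Delzant [Del] proves that a Kähler group with a solvable quotient that is not virtually nilpotent has a finite-index subgroup surjecting onto a surface group of genus at least two. The first Claim excludes such a surjection. So, after replacing $X$ by a finite étale cover, $\Lambda$ is nilpotent and torsion-free.

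By the second Claim, the cup product $\bigwedge^2H^1(X,\mathbb Q)\to H^2(X,\mathbb Q)$ is injective. Its kernel is dual to $(\gamma_2/\gamma_3)\otimes\mathbb Q$, where $\gamma_\bullet$ is the lower central series of $\pi_1^{\rm top}(X)$. Hence the commutator subgroup of $\Lambda$ is finite, and so trivial.

Thus $\Lambda=H_1(X,\mathbb Z)$, this group is torsion-free, and $\pi_1(X)=\hat\Lambda=\pi_1(\operatorname{Alb}X)$. ∎
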